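\documentclass[10pt, a4paper, oneside]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{mathtools}
\usepackage{geometry}
\usepackage{tikz-cd}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\MU}{\mathrm{MU}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fz}{\mathfrak{z}}
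\newcommand{\sm}{\wedge}
\newcommand{\pow}[1]{[\![#1]\!]}

\begin{document}

\title{The Completion Theorem for Complex Equivariant Bordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact Lie group and let $X$ be a finite $G$-CW complex.
We prove that the completion of $\MU_G^*(X)$ at the augmentation ideal is $\MU^*(EG\times_G X)$.
This is the exact analogue of the Atiyah--Segal theorem, which for general $G$ was available only in a derived form.
We deduce that the augmentation ideal of $\MU_G^*$ is finitely generated, and that $\MU^*(BG)$ is a finitely presented module over the power series ring on the Chern classes of any faithful representation.
\end{abstract}

\maketitle

\section{Introduction}
Atiyah and Segal \cite{AS69} showed that the $K$-theory of a Borel construction $EG\times_G X$ is the completion of the equivariant $K$-theory of $X$ at the augmentation ideal.
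One would like the same statement for the universal complex oriented theory $\MU$.
The appropriate equivariant theory is the homotopical bordism theory $\MU_G$ of tom Dieck \cite{D70}, who also constructed the comparison map.
The obstacle is that $\MU_G^*$ is not Noetherian, so that there is no Artin--Rees lemma to make completion exact.
For this reason, the completion theorem of Greenlees and May \cite{GM97} and La Vecchia \cite{LV24} is a statement about \emph{derived} completion.

In this article we prove the underived statement for all compact Lie groups.
Our substitute for the Noetherian property is the coaction of the cooperations of $\MU_T$ for a torus $T$.
These were studied by Cole, Greenlees, and Kriz \cite{CGK02} and recently computed in corrected form by Groenjes \cite{Gro26}.

\subsection{The Completion Map}
Let $G$ be a compact Lie group, and let $J_G$ be the kernel of the restriction $\MU_G^*\to \MU^*$.
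Write $E_kG$ for the $k$-fold join of $G$ with itself.
It is covered by $k$ invariant open subsets which map equivariantly to $G$, so $J_G^k$ restricts to zero in $\MU_G^*(E_kG)$.
For a $G$-space $X$, the projection $X\times E_kG\to X$ therefore induces
\[
	\alpha_k\colon \MU_G^*(X)/J_G^k\,\MU_G^*(X)\longrightarrow \MU_G^*(X\times E_kG)\cong \MU^*(E_kG\times_G X).
\]
Our main result is the following.

\begin{maintheorem}\label{theorem:A}
	Let $G$ be a compact Lie group and let $X$ be a finite $G$-CW complex.
	The maps $\alpha_k$ form a pro-isomorphism of towers.
	In particular, they induce an isomorphism
	\[
		\MU_G^*(X)^\wedge_{J_G}\xrightarrow{\ \cong\ }\MU^*(EG\times_G X).
	\]
\end{maintheorem}

For $X$ a point, this identifies $\MU^*(BG)$ with the completion of $\MU_G^*$.
This case is due to L\"offler \cite{Lof73} and Comeza\~na--May \cite{CM96} for abelian groups, and to Schwede \cite{Sch24} for products of unitary groups.
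The derived theorem, proven in \cite{GM97} for groups whose identity component is a torus and in \cite{LV24} in general, gives a spectral sequence which starts from local homology groups of $\MU_G^*(X)$.
It does not say that $\MU_G^*$ has dense image in $\MU^*(BG)$.
S.~Kriz \cite{Kri21} obtained an underived theorem for certain module theories over $\MU_G$.
To our knowledge, Theorem~\ref{theorem:A} was open for general finite groups even when $X$ is a point.

\subsection{Finiteness Statements}
Greenlees and May work with sufficiently large finitely generated subideals of $J_G$, because $J_G$ itself was not known to be finitely generated.
We settle this as well.

\begin{maintheorem}\label{theorem:B}
	Let $G$ be a closed subgroup of $U(n)$ and let $X$ be a finite $G$-CW complex.
	\begin{enumerate}[label = (\roman*)]
		\item
			The ideal $J_G$ is finitely generated, and each $\MU_G^*(X)/J_G^k\,\MU_G^*(X)$ is a finitely generated $\MU^*$-module.
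		\item
			As a module over $\MU^*(BU(n))=\MU^*\pow{c_1,\dots,c_n}$, the cohomology $\MU^*(EG\times_G X)$ has a finite resolution by finitely generated projective modules.
			In particular, it is finitely presented.
		\item
			The torsion subgroup of $\MU^*(EG\times_G X)$ has finite exponent.
	\end{enumerate}
\end{maintheorem}

Part (ii) is the bordism analogue of the finite generation theorem of Evens and Venkov for $H^*(BG)$.
Write $\MU^*(BG)\,\widehat\otimes_{\MU^*}\bZ$ for the quotient of $\MU^*(BG)$ by the closure of $\MU^{<0}\cdot \MU^*(BG)$ in the skeletal topology.
This ring is the target of Totaro's refined cycle map from the Chow ring of $BG$ \cite{Tot99}.

\begin{corollary}\label{corollary:intro-cycle}
	For every compact Lie group $G$, the ring $\MU^*(BG)\,\widehat\otimes_{\MU^*}\bZ$ is finitely generated.
\end{corollary}

\subsection{A Filtration Theorem}
Both theorems are reduced to a torus $T$ by the method of \cite{AS69}, and the new work takes place there.
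Let $B\leq T$ be a closed subgroup and let $I\subseteq \MU^*$ be a finitely generated invariant prime ideal.
Starting from $\MU^*(BT)$, divide out $I$ and the Euler classes of the characters which are trivial on $B$, and invert the Euler classes of all other characters.
Let $Z(B,I)$ be the image of $\MU^*(BT)$ in the resulting ring.
We show in Proposition~\ref{proposition:level} that $Z(B,I)$ is either zero or a domain cut out by a finite regular sequence.

\begin{maintheorem}\label{theorem:C}
	Let $T$ be a torus and let $X$ be a finite $T$-CW complex.
	The natural map
	\[
		\MU^*(BT)\otimes_{\MU_T^*}\MU_T^*(X)\longrightarrow \MU^*(ET\times_T X)
	\]
	is an isomorphism, and this module has a finite filtration whose quotients are shifts of modules $Z(B,I)$.
\end{maintheorem}

For the trivial torus, this is Landweber's filtration theorem \cite{Lan73}.
Landweber's filtration terminates because a finitely presented $\MU^*$-module is defined over a Noetherian subring.
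That argument does not apply directly here, since already the series $[p](x)$ involves infinitely many polynomial generators of $\MU^*$.
We argue by induction on the subgroup $B$ instead.
Over the locus belonging to a single subgroup, equivariant comodules are ordinary $\MU_*\MU$-comodules, so that the classical theorem handles all heights at once.
It then remains to extend the classical filtration across the boundary of this locus.

The rings $Z(B,I)$ are Borel analogues of the quotients by the invariant prime ideals of Hausmann and Meier \cite{HM23}.
Our equations for them are those of Drinfeld level structures \cite{Dri74, Str97}, which Greenlees and Strickland \cite{GS99} used to stratify the cohomology of classifying spaces at a fixed height.

\subsection*{Outline of Document}
Section~\ref{section:cooperations} collects what we need about $\MU_T$ and its comodules.
In Section~\ref{section:exactness} we show that base change to $\MU^*(BT)$ is exact on comodules, and in Section~\ref{section:level} we compute the rings $Z(B,I)$.
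Theorems~\ref{theorem:C}, \ref{theorem:A}, and \ref{theorem:B} are then proven in Sections~\ref{section:C}, \ref{section:A}, and \ref{section:B}, respectively.

\section{Equivariant Bordism and Its Cooperations}\label{section:cooperations}

We fix conventions and recall Landweber's results on $\MU_*\MU$-comodules.
We then introduce the Hopf algebroid of $\MU_T$ and describe its comodules one subgroup at a time.

\subsection{Conventions}
All rings and modules are graded cohomologically, and homology groups are regraded accordingly.
Elements are homogeneous, and power series rings and completions are formed in the graded sense.
A tower $\{M_k\}$ of graded modules is \emph{pro-zero} if for each $k$ there is an $l\geq k$ such that $M_l\to M_k$ is zero.
A map of towers is a \emph{pro-isomorphism} if its kernel and cokernel are pro-zero.

A \emph{finite $G$-spectrum} is a compact object among genuine $G$-spectra.
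We use the following standard properties of the homotopy commutative ring $G$-spectra $\MU_G$, see \cite{D70, GM97}.
They are compatible with restriction to subgroups and have Thom isomorphisms for complex $G$-vector bundles.
There is a ring map from the inflation of $\MU$ to $\MU_G$ which is an underlying equivalence.
A continuous homomorphism $G\to H$ induces a ring map $\MU_H^*\to \MU_G^*$ which preserves Euler classes.
We abbreviate $L\coloneqq \MU^*$ and $L_G\coloneqq \MU_G^*$.

\subsection{Landweber's Theorems}
Let $F$ be the universal formal group law over $L$.
For a prime $p$, let $v_h$ be the coefficient of $z^{p^h}$ in $[p](z)$, so that $v_0=p$.
We call $I_{p,h}\coloneqq (v_0,\dots,v_{h-1})$ for $0\leq h<\infty$ the \emph{Landweber ideals}; in particular $I_{p,0}=0$.
These are the finitely generated invariant prime ideals.
The sequence $v_0,v_1,\dots$ is regular, and modulo $I_{p,h}$ the lowest term of $[p](z)$ is $v_hz^{p^h}$.

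\begin{theorem}[\cite{Lan73, Lan76}, see also \cite{Hov04}]\label{theorem:landweber}
	An $\MU_*\MU$-comodule which is finitely presented over $L$ has a finite filtration by subcomodules whose quotients are shifts of comodules $L/I$, for Landweber ideals $I$.
	Every $\MU_*\MU$-comodule is a filtered colimit of finitely presented ones.
\end{theorem}

An $L$-module $D$ is \emph{Landweber exact} if $\Tor_i^L(D,L/I)=0$ for all $i>0$ and all Landweber ideals $I$.
Then $v_h$ acts injectively on $D/I_{p,h}D$.
By the theorem, we also have $\Tor^L_i(D,N)=0$ for all $i>0$ and all comodules $N$.

\subsection{Euler Classes}
From here to the end of Section~\ref{section:C}, we fix a torus $T$ of rank $n$.
We write its character group $T^*$ additively, and denote the Euler class of $\chi\in T^*$ by $e(\chi)\in L_T$.
For a closed subgroup $B\leq T$, let $B^\perp\leq T^*$ be the group of characters which are trivial on $B$, and let $\fa_B$ be the kernel of $L_T\to L_B$.
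The following is well known, see \cite{H22}.

\begin{proposition}\label{proposition:euler}
	Let $B\leq T$ be a closed subgroup.
	\begin{enumerate}[label = (\roman*)]
		\item
			The map $L_T\to L_B$ is surjective.
			The Euler classes of a basis of $B^\perp$ form a regular sequence which generates $\fa_B$.
		\item
			For every character $\chi$, we have $\fa_{B\cap \ker\chi}=\fa_B+(e(\chi))$.
		\item
			The finite $T$-spectra are generated, as a thick subcategory, by the spheres of virtual complex representations.
	\end{enumerate}
\end{proposition}
\begin{proof}
	For an abelian compact Lie group $A$, the ring $L_A$ is concentrated in even degrees \cite{Com96}.
	If $\chi\colon A\to U(1)$ is surjective, then $S(\chi)=A/\ker\chi$, and the Gysin sequence breaks up into short exact sequences $0\to L_A\to L_A\to L_{\ker\chi}\to 0$, where the first map is multiplication by $e(\chi)$.
	Applying this successively to a basis $\chi_1,\dots,\chi_s$ of $B^\perp$ gives (i).

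	By (i), the Euler class of any character of $U(1)^2$ lies in the ideal generated by the Euler classes of the two projections.
	Pulling back to $T$ gives $e(\chi\pm\chi')\in (e(\chi),e(\chi'))$.
	This implies (ii), since $(B\cap\ker\chi)^\perp=B^\perp+\bZ\chi$.
	For (iii), use $T/B\cong S(\chi_1)\times\dots\times S(\chi_s)$ and the cofiber sequences $S(\chi)_+\to S^0\to S^\chi$.
\end{proof}

\begin{definition}
	We write $R\coloneqq \MU^*(BT)$, which is an $L_T$-algebra.
	For an $L_T$-module $M$, we set $M_R\coloneqq R\otimes_{L_T}M$.
\end{definition}

If $\chi_1,\dots,\chi_n$ is any basis of $T^*$ and $x_i\coloneqq e(\chi_i)$, then $R=L\pow{x_1,\dots,x_n}$, and the image of $e(\sum c_i\chi_i)$ in $R$ is $[c_1](x_1)+_F\dots+_F[c_n](x_n)$.
The sequence $x_1,\dots,x_n$ generates $J_T$ and is regular in both $L_T$ and $R$, with quotient $L$ in both cases.
Hence
\begin{equation}\label{equation:same-quotients}
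	L_T/J_T^k\cong R/J_T^kR\quad\text{for all }k.
\end{equation}

Given $B$, we can choose the basis such that $B^\perp$ has a basis of the form
\begin{equation}\label{equation:adapted}
	m_1\chi_1,\ \dots,\ m_r\chi_r,\ \chi_{d+1},\ \dots,\ \chi_n,\qquad\text{with } r\leq d\leq n\text{ and all } m_i>1.
\end{equation}
We then say that it is \emph{adapted} to $B$.

\subsection{The Hopf Algebroid}
Let $\Gamma\coloneqq \pi_*^T(\MU_T\sm \MU_T)$, with its two units $\eta_L,\eta_R\colon L_T\to \Gamma$.
By \cite[Cor.~1.3]{Gro26}, $\Gamma$ is a localization of a polynomial algebra over $L_T$.
In particular, it is flat.
The K\"unneth map
\begin{equation}\label{equation:kunneth}
	\Gamma\otimes_{L_T}\pi_*^T(\MU_T\sm Y)\longrightarrow \pi_*^T(\MU_T\sm \MU_T\sm Y)
\end{equation}
is therefore a transformation of homology theories in $Y$.
It is an isomorphism on spheres of virtual complex representations by the Thom isomorphism, and hence on all $T$-spectra by Proposition~\ref{proposition:euler}(iii).
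As usual, it follows that $(L_T,\Gamma)$ is a flat Hopf algebroid and that $\MU_T$-homology takes values in its abelian category of comodules.
By duality, $\MU_T^*(X)$ is naturally a comodule for every finite $T$-spectrum $X$.

From now on, \emph{comodule} without qualification means $\Gamma$-comodule.
We write the coaction as $\psi\colon M\to \Gamma\otimes_{L_T}M$, where the tensor product uses $\eta_R$, so that $\psi(am)=\eta_L(a)\psi(m)$.

The two ring maps $\MU_T\to \MU_T\sm\MU_T$ give two Thom classes for each representation, and these differ by a unit.
Thus, if $e$ is a product of Euler classes, there is a unit $g_e\in\Gamma$ with
\begin{equation}\label{equation:units}
	\eta_L(e)=g_e\cdot\eta_R(e).
\end{equation}

\begin{definition}
	For a closed subgroup $B\leq T$, let $\cE_B\subseteq L_T$ be the multiplicative set generated by the $e(\chi)$ with $\chi\notin B^\perp$.
	We set $\Phi_B\coloneqq L_B[\cE_B^{-1}]$ and $R_B\coloneqq R\otimes_{L_T}\Phi_B=(R/\fa_BR)[\cE_B^{-1}]$.
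\end{definition}

\begin{lemma}\label{lemma:subcomodules}
	Let $M$ be a comodule and let $B\leq T$ be a closed subgroup.
	\begin{enumerate}[label = (\roman*)]
		\item
			The kernel and image of multiplication by a product of Euler classes are subcomodules of $M$.
			The coaction extends uniquely to $M[\cE_B^{-1}]$.
		\item
			Let $\nu\in M[\cE_B^{-1}]$ be primitive.
			There is an $m\in M$ whose image lies in $\cE_B\cdot\nu$, such that $L_T\cdot em$ is a subcomodule of $M$ for every $e\in\cE_B$.
	\end{enumerate}
\end{lemma}
\begin{proof}
	By \eqref{equation:units}, we have $\psi(em)=g_e\cdot(1\otimes e)\psi(m)$.
	Together with the flatness of $\Gamma$, this gives (i).

	For (ii), choose $m_0\in M$ with image $e_0\nu$ for some $e_0\in\cE_B$.
	Since $\psi(e_0\nu)=g_{e_0}\otimes e_0\nu$, the element $\psi(m_0)-g_{e_0}\otimes m_0$ vanishes in $\Gamma\otimes_{L_T}M[\cE_B^{-1}]$.
	It is therefore annihilated by $1\otimes e_1$ for some $e_1\in\cE_B$.
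	For $m\coloneqq e_1m_0$ we obtain $\psi(em)=g_eg_{e_1}g_{e_0}\otimes em$.
\end{proof}

\begin{proposition}\label{proposition:strata}
	The ring $\Phi_B$ is a nonzero free $L$-module.
	The functor $N\mapsto \Phi_B\otimes_L N$ is an equivalence from $\MU_*\MU$-comodules to those $\Gamma$-comodules on which $\fa_B$ acts by zero and $\cE_B$ acts invertibly.
\end{proposition}
\begin{proof}
	Let $P$ be the $B$-geometric fixed point spectrum of $\MU_T$.
	Every proper closed subgroup of $B$ is annihilated by a character of $T$ which is nontrivial on $B$.
	So $B$-geometric fixed points are formed by smashing with the colimit of the spheres $S^V$, where $V$ runs over the complex $T$-representations with $V^B=0$.
	For an $\MU_T$-module, this has the effect of inverting $\cE_B$ in $\pi_*^B$.
	Hence $P_*=\Phi_B$.
	By \eqref{equation:kunneth} for the dual of $T/B_+$, we also have $P_*P=\Gamma\otimes_{L_T}\Phi_B$.
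	In view of \eqref{equation:units}, comodules over $(P_*,P_*P)$ are the same as $\Gamma$-comodules whose underlying module is a $\Phi_B$-module.

	By tom Dieck's calculation \cite{D70}, see also \cite[Sect.~2]{Han05}, $P_*$ is a polynomial algebra over a Laurent polynomial algebra over $L$.
	It is thus free and faithfully flat over $L$.
	The ring map $\MU\to P$ then gives $P_*P=P_*\otimes_L \MU_*\MU\otimes_L P_*$.
	The equivalence of comodule categories is now faithfully flat descent \cite{Hov02}.
\end{proof}

\section{Exactness of Base Change}\label{section:exactness}

We show that $M\mapsto M_R$ is exact on comodules.
This is a statement of equivariant Landweber exactness, a subject for which Li \cite{Li26} has recently given a general criterion.
We give a direct proof of the case we need.
It begins with a classical observation, see \cite{Lan70}.

\begin{lemma}\label{lemma:m-series}
	Let $D$ be a Landweber exact $L$-algebra and let $m\geq 1$.
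	Then $[m](z)$ is a nonzerodivisor in $D\pow{z}$, and both $D\pow{z}$ and $D\pow{z}/([m](z))$ are Landweber exact.
\end{lemma}
\begin{proof}
	Let $I$ be a Landweber ideal.
	As $L/I$ has a finite resolution by finitely generated free modules, $\Tor_*^L(-,L/I)$ commutes with products.
	So $D\pow z$ is Landweber exact, and $D\pow z/I=(D/I)\pow z$.
	If $I=0$, the lowest coefficient of $[m](z)$ is $m$.
	If $I=I_{p,h}$ with $h\geq 1$, the lowest coefficient modulo $I$ is a power of $v_h$ times an integer prime to $p$.
	In both cases this coefficient acts injectively on $D/I$, so $[m](z)$ acts injectively on $(D/I)\pow z$.
	The long exact sequence for $\Tor^L_*(-,L/I)$ finishes the proof.
\end{proof}

\begin{corollary}\label{corollary:RB-exact}
	For every closed subgroup $B\leq T$, the ring $R_B$ is Landweber exact, and $\Tor_i^{L_T}(R,\Phi_B)=0$ for $i>0$.
\end{corollary}
\begin{proof}
	Choose a basis adapted to $B$.
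	The ideal $\fa_B$ is generated by the regular sequence of Euler classes of the characters \eqref{equation:adapted}.
	Its image in $R$ is $[m_1](x_1),\dots,[m_r](x_r),x_{d+1},\dots,x_n$.
	Applying Lemma~\ref{lemma:m-series} one variable at a time, we see that this sequence is regular in $R$ and that the quotient is Landweber exact.
	In particular, $\Tor_i^{L_T}(R,L_B)=0$ for $i>0$.
	Both conclusions persist after inverting $\cE_B$.
\end{proof}

\begin{proposition}\label{proposition:exact}
	For every comodule $M$, we have $\Tor_i^{L_T}(R,M)=0$ for $i>0$.
\end{proposition}
\begin{proof}
	Call $M$ \emph{acyclic} if the conclusion holds.
	Acyclic comodules are closed under extensions, filtered colimits, and kernels of surjections.
	We prove that every comodule annihilated by $\fa_B$ is acyclic; the proposition is the case $B=T$.
	As closed subgroups satisfy the descending chain condition, we may assume this for all proper closed subgroups of $B$.

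	Let $\fa_BM=0$, and suppose first that $M[\cE_B^{-1}]=0$.
	Then $M$ is the filtered union of the subcomodules $\ker(e\colon M\to M)$ for $e\in \cE_B$.
	Factoring $e$, each of these has a finite filtration in which every quotient is annihilated by a single $e(\chi)$ with $\chi\notin B^\perp$.
	Such a quotient is annihilated by $\fa_{B\cap\ker\chi}$, so it is acyclic by induction.
	Hence $M$ is acyclic.

	In general, the kernel and cokernel of $M\to M[\cE_B^{-1}]$ are of the type just treated.
	It remains to show that $M[\cE_B^{-1}]$ is acyclic.
	By Proposition~\ref{proposition:strata}, it has the form $\Phi_B\otimes_L N$ for an $\MU_*\MU$-comodule $N$.
	Using Corollary~\ref{corollary:RB-exact} and the flatness of $\Phi_B$ over $L$, we find for $i>0$ that
	\[
		\Tor_i^{L_T}(R,\Phi_B\otimes_L N)\cong \Tor_i^{\Phi_B}(R_B,\Phi_B\otimes_L N)\cong \Tor_i^L(R_B,N)=0. \qedhere
	\]
\end{proof}

\begin{corollary}\label{corollary:borel}
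	For every finite $T$-spectrum $X$, the natural map $\MU_T^*(X)_R\to \MU_T^*(X\sm ET_+)$ is an isomorphism.
\end{corollary}
\begin{proof}
	By Proposition~\ref{proposition:exact}, both sides are cohomology theories on finite $T$-spectra.
	They agree on spheres of virtual complex representations, so Proposition~\ref{proposition:euler}(iii) applies.
\end{proof}

\section{Level Structures}\label{section:level}

We now study the modules which will appear as filtration quotients.
The point is that they are defined by finitely many equations, although their definition involves inverting Euler classes.

\begin{definition}
	Let $B\leq T$ be a closed subgroup and let $I$ be a Landweber ideal.
	We write $\fz(B,I)$ for the kernel of $R\to R_B/IR_B$, and set $Z(B,I)\coloneqq R/\fz(B,I)$.
\end{definition}

\begin{example}
	Let $T=U(1)$, let $B=C_p$, and let $I=I_{p,h}$.
	Modulo $I$, we have $[p](x)=x^{p^h}f(x)$ with $f(0)=v_h$.
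	The computation below gives $Z(B,I)=(L/I)\pow x/(f(x))$.
	This is a domain in which $x$ is nonzero, and its quotient by $x$ is $L/I_{p,h+1}$.
\end{example}

\begin{lemma}\label{lemma:complete}
	Let $Q$ be a ring which is complete and separated for the filtration by powers of an ideal $(x_1,\dots,x_d)$.
	Suppose that $\gr Q=D[X_1,\dots,X_d]$, where $D$ is a domain and $X_i$ is the class of $x_i$.
	\begin{enumerate}[label = (\roman*)]
		\item
			The ring $Q$ is a domain, and $x_1,\dots,x_d$ is a regular sequence in any order.
		\item
			If $f\in Q$ has nonzero image $\bar f$ in $D$, then $Q/(f)$ is complete and separated, with associated graded ring $(D/(\bar f))[X_1,\dots,X_d]$.
	\end{enumerate}
\end{lemma}
\begin{proof}
	As $\gr Q$ is a domain, initial forms of nonzero elements multiply.
	So multiplication by any $f\neq 0$ is injective, and it is strict for the filtration shifted by the order of $f$.
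	The sequence $0\to Q\to Q\to Q/(f)\to 0$ therefore stays exact on associated graded modules and on completions.
	This proves (ii).
	For $f=x_i$, it shows that $Q/(x_i)$ satisfies the hypotheses with one variable fewer, and (i) follows by induction.
\end{proof}

\begin{proposition}\label{proposition:level}
	Choose a basis adapted to $B$ as in \eqref{equation:adapted}, and suppose that $Z(B,I)\neq 0$.
	Then $Z(B,I)$ is a domain, and $\fz(B,I)$ is generated by a finite regular sequence.
	In $Z(B,I)$, the elements $x_1,\dots,x_d$ form a regular sequence, and $x_{d+1},\dots,x_n$ vanish.
\end{proposition}
\begin{proof}
	If a prime $q$ divides some $m_i$, then $y\coloneqq [m_i/q](x_i)$ is invertible in $R_B$ and $[q](y)=0$ there.
	So $\fz(B,I)$ contains the power series $[q](y)/y$, which is congruent to $q$ modulo $(x_1,\dots,x_n)$.
	If there were two different primes which divide some $m_i$ or lie in $I$, then $\fz(B,I)$ would contain an element congruent to $1$, that is, a unit.
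	Hence there is a prime $p$ with $I=I_{p,h}$ for some $h\geq 0$ and $m_i=p^{a_i}$ for all $i\leq r$.

	Put $Q_0\coloneqq R/(I,x_{d+1},\dots,x_n)=(L/I)\pow{x_1,\dots,x_d}$ and $y_i\coloneqq [p^{a_i-1}](x_i)$ for $i\leq r$.
	Then
	\begin{equation}\label{equation:RB}
		R_B/IR_B=Q_0[\cE_B^{-1}]/([p](y_1),\dots,[p](y_r)).
	\end{equation}
	We construct $f_1,\dots,f_r\in Q_0$ such that the rings $Q_j\coloneqq Q_0/(f_1,\dots,f_j)$ have the following properties for $0\leq j\leq r$.
	\begin{enumerate}[label = (\alph*)]
		\item
			$Q_j$ is complete and separated for the $(x_1,\dots,x_d)$-adic filtration, and $\gr Q_j=(L/I_{p,h+j})[X_1,\dots,X_d]$.
		\item
			In $Q_0$, we have $(f_1,\dots,f_j,y_1,\dots,y_j)=(v_h,\dots,v_{h+j-1},y_1,\dots,y_j)$.
		\item
			The elements $[p](y_1),\dots,[p](y_j)$ vanish in $Q_j$, and they generate the ideal $(f_1,\dots,f_j)$ after inverting $\cE_B$.
		\item
			If $\chi=c_1\chi_1+\dots+c_d\chi_d$ is not in the span of $p^{a_1}\chi_1,\dots,p^{a_j}\chi_j$, then $e(\chi)\neq 0$ in $Q_j$.
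	\end{enumerate}

	We first show that (a), (b), and (c) imply (d).
	Suppose that $c_k\neq 0$ for some $k>j$.
	By (b), the quotient of $Q_j$ by all $x_i$ with $i\neq k$ is $(L/I_{p,h+j})\pow{x_k}$.
	The image of $e(\chi)$ in this ring is $[c_k](x_k)$, which is nonzero.

	Otherwise, $\chi$ defines a nonzero element of $\bigoplus_{i\leq j}\bZ/p^{a_i}$.
	By (c), the class $e(\chi)\in Q_j$ depends only on this element.
	Suppose that $e(\chi)=0$.
	Passing to a multiple of order $p$, we obtain a relation $[b_1](y_1)+_F\dots+_F[b_j](y_j)=0$ in which some $b_k$ is prime to $p$.
	Let $Q'$ be the quotient of $Q_j$ by all $x_i$ with $i\neq k$.
	In $Q'$ we have $[b_k](y_k)=0=[p](y_k)$, so all of $y_1,\dots,y_j$ vanish.
	By (b), this gives
	\[
		Q'=(L/I_{p,h+j})\pow{x_k}/([p^{a_k-1}](x_k)).
	\]
	The series $[p^{a_k-1}](x_k)/x_k$ is nonzero in this ring and is annihilated by $x_k$.
	But $x_k$ is a nonzerodivisor in $Q'$ by (a) and Lemma~\ref{lemma:complete}(i).
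	This contradiction proves (d).

	For $j=0$, the properties (a)--(c) are clear.
	Let $j\geq 1$ and suppose that $f_1,\dots,f_{j-1}$ have been constructed.
	Consider the elements
	\[
		w=[b_1](y_1)+_F\dots+_F[b_{j-1}](y_{j-1})\in Q_{j-1},\qquad 0\leq b_i<p.
	\]
	By (d) these are $p^{j-1}$ distinct elements, and by (c) they satisfy $[p](w)=0$.
	The series $z-_Fw$ generates the kernel of the evaluation map $Q_{j-1}\pow z\to Q_{j-1}$ at $w$.
	As $Q_{j-1}$ is a domain, these series are pairwise non-associate prime elements of the domain $Q_{j-1}\pow z$.
	Since $[p](z)$ is divisible by $z^{p^h}$ and equals $[p](z-_Fw)$, it is divisible by each $(z-_Fw)^{p^h}$.
	Hence there is a series $g(z)\in Q_{j-1}\pow z$ with
	\begin{equation}\label{equation:drinfeld}
		[p](z)=g(z)\cdot\prod_w (z-_Fw)^{p^h}.
	\end{equation}
	We let $f_j\in Q_0$ be a lift of $g(y_j)$.

	Modulo $(y_1,\dots,y_j)$, equation \eqref{equation:drinfeld} becomes $[p](z)=g(z)z^{p^{h+j-1}}$.
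	So $f_j\equiv g(0)\equiv v_{h+j-1}$ in $Q_{j-1}/(y_1,\dots,y_j)$.
	This gives (b), and (a) follows from Lemma~\ref{lemma:complete}(ii).
	Evaluating \eqref{equation:drinfeld} at $y_j$, we find
	\[
		[p](y_j)=f_j\cdot\prod_w(y_j-_Fw)^{p^h}\quad\text{in } Q_{j-1}.
	\]
	Each $y_j-_Fw$ is the Euler class of a character which is nontrivial on $B$, so (c) holds.
	This completes the construction.

	By (c) and \eqref{equation:RB}, we have $R_B/IR_B=Q_r[\cE_B^{-1}]$.
	By (d), the domain $Q_r$ injects into this localization, so $Z(B,I)=Q_r$.
	The ideal $\fz(B,I)$ is thus generated by $x_{d+1},\dots,x_n$, the elements $v_0,\dots,v_{h-1}$, and lifts of $f_1,\dots,f_r$.
	Each of these is nonzero in the quotient by the preceding ones, which is a domain, so the sequence is regular.
	The statement about $x_1,\dots,x_d$ follows from (a) and Lemma~\ref{lemma:complete}(i).
\end{proof}

\begin{definition}
	An $R$-module is \emph{Landweber filtered} if it has a finite filtration whose quotients are shifts of modules $Z(B,I)$.
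\end{definition}

\begin{corollary}\label{corollary:filtered}
	Let $W$ be a Landweber filtered $R$-module.
	\begin{enumerate}[label = (\roman*)]
		\item
			$W$ has a finite resolution by finitely generated free $R$-modules.
		\item
			For $i>0$, the tower $\{\Tor_i^R(R/J_T^kR,W)\}_k$ is pro-zero.
		\item
			The torsion subgroup of $W$ has finite exponent.
	\end{enumerate}
\end{corollary}
\begin{proof}
	All three properties are preserved by extensions, so we may assume that $W=Z(B,I)\neq 0$.
	Then (i) is given by a Koszul complex, and (iii) holds because $W$ is a domain.

	For (ii), choose a basis adapted to $B$.
	The ideals $(x_1^k,\dots,x_n^k)$ and $J_T^kR$ are mutually cofinal, so the tower is pro-isomorphic to the Koszul homology tower $\{H_i(x_1^k,\dots,x_n^k;W)\}_k$.
	By Proposition~\ref{proposition:level}, this Koszul homology is the exterior algebra over $W/(x_1^k,\dots,x_d^k)$ on generators $\epsilon_{d+1},\dots,\epsilon_n$ of homological degree one.
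	The transition maps send $\epsilon_l$ to $x_l\epsilon_l=0$.
\end{proof}

\section{Theorem C and Comodules}\label{section:C}

We now prove a filtration theorem for comodules and apply it to the cohomology of finite $T$-spectra.
We repeatedly use the following standard fact.
If two modules in a short exact sequence have resolutions by finitely generated free modules, possibly of infinite length, then so does the third.
Also, the kernel of a surjection from a finitely presented module onto a module with such a resolution is finitely presented.

\begin{theorem}\label{theorem:filtration}
	Let $M$ be a comodule such that $M_R$ is finitely presented over $R$.
	Then $M_R$ is Landweber filtered.
\end{theorem}
\begin{proof}
	Call a comodule \emph{finite} if it satisfies the hypothesis.
	We prove the theorem for finite comodules annihilated by $\fa_B$, assuming it for all proper closed subgroups of $B$.
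	The case $B=T$ is the claim.
	Throughout, we use that $M\mapsto M_R$ is exact by Proposition~\ref{proposition:exact}.

	\medskip\noindent
	\emph{Step 1: The case $M_R[\cE_B^{-1}]=0$.}
	As $M_R$ is finitely generated, it is annihilated by a product $e(\lambda_1)\cdots e(\lambda_t)$ with all $\lambda_i\notin B^\perp$.
	We induct on $t$, the case $t=0$ being trivial.
	By Lemma~\ref{lemma:subcomodules}(i), $M'\coloneqq e(\lambda_1)M$ is a subcomodule.
	The quotient $M/M'$ is finite and is annihilated by $\fa_{B\cap\ker\lambda_1}$, so $(M/M')_R$ is Landweber filtered by the induction on subgroups.
	By Corollary~\ref{corollary:filtered}(i), it follows that $M'_R$ is finitely presented.
	As $M'_R=e(\lambda_1)M_R$ is annihilated by $e(\lambda_2)\cdots e(\lambda_t)$, it is Landweber filtered, and so is $M_R$.

	\medskip\noindent
	\emph{Step 2: A finitely presented approximation.}
	Let $M$ be any finite comodule annihilated by $\fa_B$.
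	By Proposition~\ref{proposition:strata}, there is an $\MU_*\MU$-comodule $N$ with $M[\cE_B^{-1}]=\Phi_B\otimes_L N$.
	Then
	\[
		M_R[\cE_B^{-1}]=R_B\otimes_L N
	\]
	is finitely presented over $R_B$.
	We claim that there is a map $N'\to N$ from a finitely presented $\MU_*\MU$-comodule which becomes an isomorphism after applying $R_B\otimes_L-$.
	Note that this functor is exact on $\MU_*\MU$-comodules by Corollary~\ref{corollary:RB-exact}.

	By Theorem~\ref{theorem:landweber}, there is a map $N_0\to N$ from a finitely presented comodule which becomes surjective.
	Let $K$ be its kernel.
	Then $R_B\otimes_L K$ is the kernel of a surjection of finitely presented $R_B$-modules, so it is finitely generated.
	By Theorem~\ref{theorem:landweber} again, there is a finitely generated subcomodule $K'\subseteq K$ with $R_B\otimes_L K'=R_B\otimes_L K$.
	The comodule $N'\coloneqq N_0/K'$ has the required properties.

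	\medskip\noindent
	\emph{Step 3: Extending the filtration.}
	The comodule $N'$ has a filtration as in Theorem~\ref{theorem:landweber}, say of length $\ell$.
	We induct on $\ell$.
	If $\ell=0$, then Step~1 applies.
	Otherwise, the first stage $N_1'\subseteq N'$ is a shift of $L/I$ for a Landweber ideal $I$.
	Let $\nu\in N$ be the image of its generator.
	This is a primitive element, and we also write $\nu$ for its images in $M[\cE_B^{-1}]$ and $M_R[\cE_B^{-1}]$.
	Since
	\[
		R_B\otimes_L N_1'\longrightarrow R_B\otimes_L N'\cong M_R[\cE_B^{-1}]
	\]
	is injective, the annihilator in $R$ of $\nu\in M_R[\cE_B^{-1}]$ is $\fz(B,I)$.

	Choose $m\in M$ as in Lemma~\ref{lemma:subcomodules}(ii).
	The ideal $\fz(B,I)$ is finitely generated by Proposition~\ref{proposition:level}.
	After multiplying $m$ by an element of $\cE_B$, we may therefore assume that $\fz(B,I)$ annihilates $1\otimes m$ already in $M_R$.
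	The annihilator of $1\otimes m$ is then exactly $\fz(B,I)$, since it is contained in the annihilator of $\nu$.
	So $M'\coloneqq L_T\cdot m$ is a subcomodule for which $M'_R\subseteq M_R$ is a shift of $Z(B,I)$.

	The quotient $M/M'$ is finite and is annihilated by $\fa_B$, and we have $(M/M')[\cE_B^{-1}]=\Phi_B\otimes_L(N/L\nu)$.
	The map $N'/N_1'\to N/L\nu$ becomes an isomorphism after applying $R_B\otimes_L-$, and its source has a filtration of length $\ell-1$.
	By induction, $(M/M')_R$ is Landweber filtered, and hence so is $M_R$.
\end{proof}

Together with Corollary~\ref{corollary:borel}, the following proves Theorem~\ref{theorem:C}.

\begin{theorem}\label{theorem:C-spectra}
	For every finite $T$-spectrum $X$, the $R$-module $\MU_T^*(X)_R$ is Landweber filtered.
\end{theorem}
\begin{proof}
	By Theorem~\ref{theorem:filtration}, it suffices to show that the comodule $\MU_T^*(X)$ is finite.
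	Let $f\colon M\to M'$ be a map of finite comodules.
	Its cokernel is clearly finite.
	By Theorem~\ref{theorem:filtration} and Corollary~\ref{corollary:filtered}(i), the source, target, and cokernel of $f_R$ have resolutions by finitely generated free modules.
	Hence so do the image and kernel of $f_R$.
	By exactness, the kernel of $f$ is finite.

	Finite comodules are also closed under extensions and retracts.
	The finite $T$-spectra $X$ for which $\MU_T^*(X)$ is finite therefore form a thick subcategory.
	It contains the spheres of virtual complex representations, whose cohomology is free of rank one.
	We conclude by Proposition~\ref{proposition:euler}(iii).
\end{proof}

\section{Theorem A and the Passage from Tori}\label{section:A}

We prove Theorem~\ref{theorem:A} for all finite $G$-spectra $X$, with $X\times E_kG$ replaced by $X\sm E_kG_+$.
As in \cite{AS69}, we treat first tori, then unitary groups, and then their closed subgroups.

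We may replace the joins $E_kG$ by any increasing sequence of finite free $G$-complexes whose connectivity tends to infinity, since any two such sequences are isomorphic as ind-objects of the equivariant homotopy category.
Similarly, we may replace the powers of $J_G$ by any cofinal sequence of ideals.

\subsection{Tori}

\begin{proposition}\label{proposition:A-torus}
	Theorem~\ref{theorem:A} holds for a torus $T$.
\end{proposition}
\begin{proof}
	Let $M\coloneqq \MU_T^*(X)$.
	By Proposition~\ref{proposition:exact} and \eqref{equation:same-quotients}, there are natural isomorphisms
	\[
		\Tor_i^{L_T}(L_T/J_T^k,M)\cong \Tor_i^R(R/J_T^kR,M_R).
	\]
	By Theorem~\ref{theorem:C-spectra} and Corollary~\ref{corollary:filtered}(ii), these towers are pro-zero for $i>0$.
	Since $x_1,\dots,x_n$ is a regular sequence in $L_T$ which generates $J_T$, the Koszul homology towers $\{H_i(x_1^k,\dots,x_n^k;M)\}_k$ are pro-zero for $i>0$ as well.

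	Let $E_k\coloneqq S(\chi_1^{\oplus k})\times\dots\times S(\chi_n^{\oplus k})$.
	The Spanier--Whitehead dual of $E_{k+}$ is the smash product of the cofibers of the maps $S^{-k\chi_i}\to S^0$.
	It has a filtration with $n+1$ stages, which is natural in $k$.
	By the Thom isomorphism, the associated spectral sequence takes the form
	\[
		E^2_{i,*}=H_i(x_1^k,\dots,x_n^k;M)\Longrightarrow \MU_T^*(X\sm E_{k+}),\qquad 0\leq i\leq n,
	\]
	with the usual transition maps on Koszul homology.
	All columns with $i>0$ are pro-zero.
	Hence the edge maps $M/(x_1^k,\dots,x_n^k)M\to \MU_T^*(X\sm E_{k+})$ form a pro-isomorphism.
\end{proof}

\subsection{Unitary Groups}
Let $U\coloneqq U(n)$, and let $T\leq U$ be the diagonal torus with its standard basis of characters.
We use Schwede's equivariant Chern classes.

\begin{theorem}[\cite{Sch24}]\label{theorem:schwede}
	There are classes $c_1,\dots,c_n\in L_U$ which generate $J_U$, and whose restrictions to $T$ are the elementary symmetric polynomials in $x_1,\dots,x_n$.
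\end{theorem}

It follows that $x_i^n\in J_UL_T\subseteq J_T$.
So $J_U$ and $J_T$ define the same adic topology on every $L_T$-module.

\begin{lemma}\label{lemma:retraction}
	There are an element $u\in 1+J_U$ and an $L_U$-linear map $\tau\colon \MU_T^*(Y)\to \MU_U^*(Y)$, natural in the $U$-spectrum $Y$, such that $\tau\circ\res^U_T$ is multiplication by $u$.
\end{lemma}
\begin{proof}
	The flag manifold $U/T$ is a closed complex $U$-manifold of real dimension $n(n-1)$.
	The Thom isomorphism and the Pontryagin--Thom collapse give a natural Gysin map
	\[
		\pi_!\colon \MU_T^*(Y)\cong \MU_U^*(Y\sm U/T_+)\longrightarrow \MU_U^{*-n(n-1)}(Y),
	\]
	which satisfies the projection formula.
	Let $\xi\coloneqq \pm x_1^{n-1}x_2^{n-2}\cdots x_{n-1}\in L_T$.
	For a suitable sign, its image in the top non-equivariant cohomology group $\MU^{n(n-1)}(U/T)\cong\bZ$ is the class of a point.
	Then $u\coloneqq \pi_!(\xi)$ has augmentation $1$, and we set $\tau(m)\coloneqq \pi_!(\xi m)$.
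\end{proof}

\begin{proposition}\label{proposition:A-unitary}
	Theorem~\ref{theorem:A} holds for $U=U(n)$.
\end{proposition}
\begin{proof}
	Let $Y$ be a finite $U$-spectrum.
	Its restriction to $T$ is again finite.
	Lemma~\ref{lemma:retraction} gives a commutative diagram of towers
	\[
		\begin{tikzcd}
		\MU_U^*(Y)/J_U^k \arrow[r, "\res"] \arrow[d, "\alpha_k"] & \MU_T^*(Y)/J_U^k \arrow[r, "\tau"] \arrow[d] & \MU_U^*(Y)/J_U^k \arrow[d, "\alpha_k"] \\
		\MU_U^*(Y\sm E_kU_+) \arrow[r, "\res"] & \MU_T^*(Y\sm E_kU_+) \arrow[r, "\tau"] & \MU_U^*(Y\sm E_kU_+).
		\end{tikzcd}
	\]
	Both horizontal composites are multiplication by $u$.
	They are isomorphisms, because $J_U^k$ annihilates every module in the diagram.
	The middle vertical map is a pro-isomorphism by Proposition~\ref{proposition:A-torus}, since the $J_U$-adic and $J_T$-adic topologies agree.
	So $\{\alpha_k\}$ is a retract of a pro-isomorphism, and hence is one.
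\end{proof}

\subsection{The General Case}

\begin{proof}[Proof of Theorem~\ref{theorem:A}]
	Embed $G$ in some $U=U(n)$, and let $X$ be a finite $G$-spectrum.
	Applying Proposition~\ref{proposition:A-unitary} to the induced spectrum $Y=U_+\sm_G X$, we obtain a pro-isomorphism
	\begin{equation}\label{equation:G-pro}
		\{\MU_G^*(X)/J_U^k\,\MU_G^*(X)\}_k\longrightarrow \{\MU_G^*(X\sm E_kU_+)\}_k.
	\end{equation}
	The $E_kU$ are finite free $G$-complexes of increasing connectivity.
	It therefore remains to show that $J_UL_G$ and $J_G$ define the same topology.

	Clearly $J_UL_G\subseteq J_G$.
	For the converse, take $X=S^0$ in \eqref{equation:G-pro}.
	As the kernel is pro-zero, there is a $k$ such that the kernel of $L_G\to \MU_G^*(E_kU)$ is contained in $J_UL_G$.
	Since $E_kU$ is a finite free $G$-complex, this kernel contains a power of $J_G$.
	Hence
	\begin{equation}\label{equation:radical}
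		J_G^a\subseteq J_UL_G\subseteq J_G\quad\text{for some }a,
	\end{equation}
	and $\{\alpha_k\}$ is a pro-isomorphism.

	The source of $\{\alpha_k\}$ has surjective transition maps, so the target satisfies the Mittag-Leffler condition.
	By the Milnor sequence, the limit of the target is $\MU_G^*(X\sm EG_+)$.
	For a finite $G$-CW complex $X$, this gives $\MU_G^*(X)^\wedge_{J_G}\cong\MU^*(EG\times_G X)$.
\end{proof}

\section{Theorem B and Finite Generation}\label{section:B}

We finish by deducing the finiteness statements from the introduction.
Let $G$ be a closed subgroup of $U=U(n)$ and let $X$ be a finite $G$-CW complex.

\begin{proof}[Proof of Theorem~\ref{theorem:B}]
	For (i), write $M\coloneqq \MU_G^*(X)$ and fix $k$.
	By Theorem~\ref{theorem:A}, there are $l'\geq l\geq k$ such that the surjection $M/J_G^{l'}M\to M/J_G^kM$ factors $L$-linearly through $\MU^*(E_lG\times_G X)$.
	The space $E_lG\times_G X$ has the homotopy type of a finite complex, so its cohomology is finitely generated over the coherent ring $L$.
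	Hence $M/J_G^kM$ is finitely generated over $L$.

	By \eqref{equation:radical}, it follows that $L_G/J_UL_G$ is a finitely generated $L$-module.
	The augmentation splits this module as $L\oplus J_G/J_UL_G$, so $J_G/J_UL_G$ is finitely generated over $L$.
	As $J_UL_G$ is generated by the restrictions of $c_1,\dots,c_n$, the ideal $J_G$ is finitely generated.

	For (ii) and (iii), let $Y\coloneqq U_+\sm_G X_+$.
	We apply Lemma~\ref{lemma:retraction} to $Y\sm EU_+$.
	By the projection formula, the map $\tau$ is linear over $\MU_U^*(EU)=\MU^*(BU(n))$, and $u$ is a unit in this ring.
	Therefore
	\[
		\MU^*(EG\times_G X)\cong \MU_U^*(Y\sm EU_+)
	\]
	is a direct summand, as an $\MU^*(BU(n))$-module, of $\MU_T^*(Y\sm ET_+)$.
	The latter is a Landweber filtered $R$-module by Corollary~\ref{corollary:borel} and Theorem~\ref{theorem:C-spectra}.
	Now (iii) follows from Corollary~\ref{corollary:filtered}(iii).
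	The ring $R$ is free of rank $n!$ over $\MU^*(BU(n))$.
	So (ii) follows from Corollary~\ref{corollary:filtered}(i), because having a finite resolution by finitely generated projective modules passes to direct summands.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:intro-cycle}]
	Every homogeneous element of $L\pow{c_1,\dots,c_n}$ is the sum of a polynomial in $\bZ[c_1,\dots,c_n]$ and a limit of elements of $L^{<0}\cdot L[c_1,\dots,c_n]$.
	By Theorem~\ref{theorem:B}(ii), the ring $\MU^*(BG)\,\widehat\otimes_{\MU^*}\bZ$ is therefore a finitely generated module over $\bZ[c_1,\dots,c_n]$.
\end{proof}

\begin{remark}
	The induction in Theorem~\ref{theorem:filtration} is not effective.
	We obtain no bound, in terms of $G$, on the number or the degrees of the generators in Theorem~\ref{theorem:B}.
\end{remark}

\end{document}
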